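\documentclass[11pt]{article}
\usepackage[a4paper,width=150mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\OO}{\mathrm O}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Xodd}{X_{\mathrm{odd}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\interior}{int}

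\title{Hyperbolic manifolds in every cobordism class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in every dimension $n\ge2$, each unoriented cobordism class contains a connected closed hyperbolic manifold, and that an oriented cobordism class contains one exactly when it has finite order. The main step shows that a connected closed manifold with even Euler characteristic and zero rational Pontryagin classes receives a tangential map of degree one from a closed hyperbolic manifold. We also exhibit closed hyperbolic manifolds of odd Euler characteristic in all even dimensions.
\end{abstract}

\section{Introduction}\label{sec:intro}
Let $\cN_n$ and $\Omega_n$ be the unoriented and oriented cobordism groups of closed smooth $n$-manifolds. By Thom~\cite{thom}, the former assemble into a polynomial ring
\[
 \cN_*\simeq\ZZ_2[x_d : d\ge2,\ d\ne2^j-1].
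\]
Which classes can be represented under a curvature condition depends strongly on the condition. Flat manifolds only give the zero class, by Hamrick and Royster~\cite{hr}. Ontaneda~\cite{ontaneda} showed that manifolds with curvature in $[-1-\epsilon,-1]$ give all classes, for any $\epsilon>0$.

For constant curvature $-1$, Chen~\cite{chen} constructed a closed hyperbolic manifold that does not bound in each dimension $n\ge4$ with $n\not\equiv3\pmod4$. He asked what happens in the other dimensions, which classes contain (connected) hyperbolic manifolds, and whether there are orientable examples. More recently, Bustamante, Reyes and Riolo~\cite{brr} obtained closed hyperbolic manifolds with many nonzero characteristic classes by hyperbolizing flat manifolds; these examples all bound. We answer the three questions.

\begin{thm}\label{thm:unoriented}
For each $n\ge2$, every class in $\cN_n$ contains a connected closed hyperbolic manifold. It can be chosen among the finite covers of the arithmetic orbifold $\OO(q,\ZZ[\omega])\backslash\HH^n$, where $\omega=\frac{1+\sqrt5}2$ and $q=-\omega x_0^2+x_1^2+\dots+x_n^2$.
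\end{thm}

Thus non-bounding closed hyperbolic manifolds exist in every dimension $n\ge4$, including $n=2^j-1$. Closed hyperbolic manifolds of odd Euler characteristic exist in all even dimensions; the earlier examples that we know have dimension $2$ or $4$, see~\cite{rt,chen}.

\begin{thm}\label{thm:oriented}
For each $n\ge2$, a class in $\Omega_n$ contains a connected closed oriented hyperbolic manifold if and only if it has finite order.
\end{thm}

By Wall's description of $\Omega_*$~\cite{wall}, non-bounding orientable closed hyperbolic $n$-manifolds therefore exist exactly for $n=5,9,10,11$ and $n\ge13$.

Both theorems rest on the following one. A map $f\colon M\to N$ is \emph{tangential} if $TM$ and $f^*TN$ are stably isomorphic.

\begin{thm}\label{thm:tangential}
Let $N$ be a connected closed $n$-manifold, $n\ge2$, with even Euler characteristic. There is a tangential map of degree one from a connected closed hyperbolic $n$-manifold to $N$ if and only if the rational Pontryagin classes of $N$ vanish.
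\end{thm}

As a by-product we obtain a statement conjectured by Kotschick and L\"oh~\cite{kl}, which was known for $n\le4$, see Gaifullin~\cite{gaifullin}.

\begin{cor}\label{cor:domination}
Every connected closed oriented $n$-manifold, $n\ge2$, receives a map of nonzero degree from a connected closed oriented hyperbolic $n$-manifold.
\end{cor}

To prove Theorem~\ref{thm:tangential}, we first replace $N$ by a manifold $E$ whose tangent bundle has a finite structure group $P$. Such a manifold need not be flat, but it is the union of two flat pieces $E_+$ and $E_-$, folded along their common boundary. We turn both into hyperbolic pieces by pulling back a $P$-equivariant map from a hyperbolic manifold to $\RR^n$. Because of the fold, the two pieces lie on the same side of their boundary and cannot be glued. The key point is that the second piece embeds in a closed hyperbolic manifold. Its complement lies on the other side, and can be glued to the first piece.

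The map to $\RR^n$ is a version of the strict hyperbolization of Charney and Davis~\cite{cd} in which the walls may meet at angles other than $\pi/2$. Pieces whose disjoint walls are far apart were used by Ontaneda~\cite{ontaneda}. In the right-angled case, pieces that are stably parallelizable and have connected faces were obtained by separability in~\cite{brr}; Lemmas~\ref{lem:vertical} and~\ref{lem:clean} are our analogs of these properties. The idea of changing the cobordism class by regluing an otherwise unknown arithmetic manifold along a known hypersurface comes from~\cite{chen}. Our hypersurfaces, however, are not totally geodesic.

We leave two related questions open.

\begin{question}
Does Theorem~\ref{thm:tangential} hold when $\chi(N)$ is odd?
\end{question}

\begin{question}
Does every spin cobordism class of finite order, in dimension $n\ge2$, contain a hyperbolic manifold?
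\end{question}

\subsection*{Structure of the paper}
Section~\ref{sec:cobordism} is purely topological, and produces the folded manifolds $E$. Section~\ref{sec:walls} proves an embedding theorem for complexes immersed in certain arithmetic manifolds. Section~\ref{sec:hyperbolization} constructs the map to $\RR^n$. In Section~\ref{sec:main} we carry out the gluing, treat odd Euler characteristic, and prove the results above.

\section{Cobordism classes and finite structure groups}\label{sec:cobordism}
We assume $n\ge3$ unless stated otherwise, and write $\varepsilon$ for the trivial line bundle. A tangential map $f\colon M\to N$ of connected closed $n$-manifolds preserves the orientation system $\ZZ^w$, so it has a degree, defined up to sign by its action on $H_n(\,\cdot\,;\ZZ^w)\simeq\ZZ$. If the degree is one, then $f^*$ is injective on cohomology by Poincar\'e duality, and $M$ and $N$ have the same Stiefel--Whitney numbers. Hence $[M]=[N]$ in $\cN_n$.

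Split $\RR^n$ into \emph{blocks}: $r=\lfloor n/2\rfloor$ coordinate planes, and one coordinate line if $n$ is odd. Let $G<\OO(n)$ be the group of isometries that permute the blocks. It is the normalizer of the maximal torus $T=\mathrm{SO}(2)^r$.

\begin{defin}
For even $m\ge2$, let $\cU_m$ consist of the $2m$ vectors $(\cos\frac{\pi l}m,\sin\frac{\pi l}m)$ in each plane block, together with the two unit vectors of the line block. Let $P_m$ be the stabilizer of $\cU_m$ in $G$. A \emph{$P_m$-bundle} over $E$ is a vector bundle $\widetilde E\times_{P_m}\RR^n$, where $\widetilde E\to E$ is a principal $P_m$-covering, possibly disconnected.
\end{defin}

The group $P_m$ is finite and contains the reflections in the vectors of $\cU_m$. We have $G=TP_m$, and $T\cap P_m$ is the $2m$-torsion subgroup of $T$. A sum of $n$ line bundles is a $P_2$-bundle.

We will use a standard remark. Let $V$ be a vector bundle over a connected space $B$, and let $E\to B$ be a map from a closed manifold under which $V$ pulls back stably to $TE$. Then these data extend over the trace of a suitable connected sum of the components of $E$. So $E$ may be assumed connected.

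\subsection{Sums of line bundles}
The classes that contain a manifold with split tangent bundle were determined by Iberkleid~\cite{iberkleid}. We include a proof of the statement that we need. It uses $\RP^2$-bundles as generators, an idea found in Stong~\cite{stong}.

\begin{prop}\label{prop:split}
Every class in $\cN_n$ has a representative whose tangent bundle is stably a sum of $n+1$ line bundles. Every class with even Euler characteristic has a connected representative whose tangent bundle is stably a sum of $n$ line bundles.
\end{prop}
\begin{proof}
Let $B_1=S^1$, with the M\"obius bundle $\lambda_1$, and let $B_{i+1}=\PP(\lambda_i\oplus\varepsilon)$, with the tautological bundle $\lambda_{i+1}$. The relation $w_1(\lambda_{i+1})^2=w_1(\lambda_i)w_1(\lambda_{i+1})$ gives $w_1(\lambda_i)^i\ne0$. Moreover, $TB_i$ is the sum of $\varepsilon$ and $i-1$ line bundles. For $i,j\ge1$, consider
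\[
 Z_{i,j}=\PP(\varepsilon\oplus\lambda_i\oplus\lambda_j)\longrightarrow B_i\times B_j,
\]
of dimension $d=i+j+2$ and Euler characteristic zero. Its vertical tangent bundle is stably a sum of three line bundles, so $TZ_{i,j}$ is stably a sum of $d-1$ line bundles.

Let $a,b,c$ be the classes $w_1$ of $\lambda_i$, $\lambda_j$ and the tautological bundle of $Z_{i,j}$. The $d$-th power sum of the Stiefel--Whitney roots of $Z_{i,j}$ is $s_d=c^d+(c+a)^d+(c+b)^d$. We reduce it modulo $c(c+a)(c+b)$ by Lagrange interpolation and take the coefficient of $c^2$. This shows that $s_d[Z_{i,j}]$ is the coefficient of $a^ib^j$ in
\[
 \frac{a^{d+1}+b^{d+1}+(a+b)^{d+1}}{ab(a+b)}\in\ZZ_2[a,b].
\]
Let $d\ge4$, with $d+1$ not a power of two. This polynomial is then nonzero, symmetric, and invariant under $b\mapsto a+b$. It cannot be $a^{d-2}+b^{d-2}$, so it contains a monomial with $i,j\ge1$. Let $z_d$ be the class of the corresponding $Z_{i,j}$.

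By Thom's criterion~\cite{thom}, $[\RP^2]$ and the $z_d$ generate $\cN_*$. The classes of even Euler characteristic are thus those of the ideal generated by the $z_d$. Both statements now follow by induction on the dimension, starting from dimension $0$. A class in $z_d\cN_{n-d}$ needs $(d-1)+(n-d+1)=n$ line bundles. A class of odd Euler characteristic is the sum of an even one and $[\RP^n]$, which needs $n+1$. Connectedness follows from the remark above; for the zero class take a torus.
\end{proof}

\subsection{Reducing the structure group}
The next proof combines the transfer of Becker and Gottlieb~\cite{bg} with the familiar approximation of a torus by its finite subgroups.

\begin{prop}\label{prop:finite}
Let $N$ be a connected closed $n$-manifold with even Euler characteristic and zero rational Pontryagin classes. There is a tangential map $E\to N$ of degree one, where $E$ is connected and closed and $TE$ is stably a $P_m$-bundle for some $m$.
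\end{prop}
\begin{proof}
Collapsing a connected summand $S^1\times S^{n-1}$ or $S^2\times S^{n-2}$ is a tangential map of degree one. We may therefore assume $\chi(N)=0$.

Let $\Fr\to N$ be the orthonormal frame bundle, and put $B_H=\Fr/H$ for closed $H<\OO(n)$. The pullback of $TN$ to $B_{P_m}$ is a $P_m$-bundle. For a space $B$ over $N$, let $\Omega(B)$ be the bordism group of closed $n$-manifolds $E\to B$ with a stable isomorphism between $TE$ and the pullback of $TN$. This is $\pi_0$ of the Thom spectrum $B^{-TN}$, and $\Omega(B)\otimes\QQ\simeq H_n(B;\QQ^w)$. It suffices to find an element of some $\Omega(B_{P_m})$ that has degree one over $N$.

The fiber $\OO(n)/G$ of $B_G\to N$ has the rational homology of a point. The zero set of a generic vertical vector field on $B_G$ has the vertical tangent bundle as its normal bundle. So it defines an element of $\Omega(B_G)$, whose degree is $\chi(\OO(n)/G)=1$. Let $B_\infty$ be the mapping telescope of the spaces $B_{P_m}$ for $m=2!,3!,\dots$. We finish by showing that $\Omega(B_\infty)\to\Omega(B_G)$ is onto.

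First, the cokernel is torsion. Indeed, $\Fr$ is a principal $\mathrm{SO}(n)$-bundle over the orientation cover of $N$, with zero rational Pontryagin and Euler classes. Its rational Serre spectral sequence degenerates, so $H_n(\Fr;\QQ)$ surjects onto $H_n(N;\QQ^w)\simeq H_n(B_G;\QQ^w)$. This map factors through $B_\infty$.

Second, the cokernel is torsion-free. The fiber of $B_{P_m}\to B_G$ is the torus $T/(T\cap P_m)$, and passing from $m=j!$ to $m=(j+1)!$ acts on its first homology as multiplication by $j+1$. Hence $B_\infty\to B_G$ is an isomorphism on homology with coefficients in $\ZZ^w/p$, for every prime $p$. The cofiber $C$ of the map of Thom spectra is bounded below and has no mod $p$ homology. By the Hurewicz theorem, multiplication by $p$ is an equivalence of $C$. So $\pi_0C$ is a rational vector space, and it contains the cokernel.
\end{proof}

\begin{lemma}\label{lem:unstable}
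Let $E$ be a connected closed $n$-manifold and let $V$ be a bundle of rank $n$ stably isomorphic to $TE$. There is a connected sum $E'$ of $E$ with copies of $S^2\times S^{n-2}$ and at least one copy of $S^1\times S^{n-1}$, such that $TE'$ is isomorphic to the pullback of $V$ under the collapse $E'\to E$.
\end{lemma}
\begin{proof}
As $n+1>\dim E$, there is an isomorphism $\Phi\colon TE\oplus\varepsilon\to V\oplus\varepsilon$. If $\Phi(0,1)$ and $(0,1)$ are homotopic as nowhere zero sections, then $TE\simeq V$. The only obstruction is an element $d\in H^n(E;\ZZ^w)\simeq\ZZ$.

Over a small ball, we may assume that $V$ is trivial and that $\Phi$ is the standard framing of a flat disc in $\RR^n\subset\RR^{n+1}$. Attach a small trivial $i$-handle to the lower half-space within this disc, and replace the disc by the new framed hypersurface. This adds a summand $S^i\times S^{n-i}$ to $E$. It adds to $d$ the degree of the Gauss map, which is $(-1)^i$ by Hopf's theorem, up to a sign independent of $i$. Using $i=1$ and $i=2$ suitably many times, we reach $d=0$.
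\end{proof}

\subsection{Folding}
We use the Gromov--Phillips theorem~\cite{phillips,gromov}: if $U$ is an open manifold and $\mathcal F$ is a foliation with normal bundle $\nu$, then the differential is a weak equivalence from the space of maps of $U$ transverse to $\mathcal F$ to the space of bundle epimorphisms $TU\to\nu$. The rest of the next proof is the pleating trick of Po\'enaru, see~\cite{gromov}.

Let $E$ be a connected closed $n$-manifold with $TE\simeq V=\widetilde E\times_P\RR^n$, where $P=P_m$. Fix a closed ball $D\subset E$, and identify it with one of its lifts to $\widetilde E$.

\begin{lemma}\label{lem:fold}
We can write $E=E_+\cup E_-$, where $E_\pm$ are compact $n$-manifolds meeting along their common boundary $S$, and $E_-\subset\interior D$, so that the following holds. There are a $P$-equivariant immersion $s_+\colon\widetilde E_+\to\RR^n$, an immersion $s_-\colon E_-\to\RR^n$, and collars $S\times[0,1]\subset E_\pm\cap\interior D$ of $S=S\times\{0\}$, on which $s_+$ and $s_-$ are the same map $S\times[0,1]\to\RR^n$.
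\end{lemma}
\begin{proof}
Let $U$ be $E$ minus the center of $D$. Foliate the total space of $V$ by the images of the sets $\widetilde E\times\{v\}$. By the Gromov--Phillips theorem, the zero section over $U$ is homotopic to a transverse map. Lifting it to $\widetilde E\times\RR^n$ and projecting, we get an equivariant immersion $s\colon\widetilde U\to\RR^n$, whose differential is homotopic to the given trivialization of $T\widetilde E$. Choose an embedding $s'\colon D\to\RR^n$ whose differential is also homotopic to this trivialization.

Let $S^{n-1}\times(-2,2)\subset U\cap\interior D$ be a round annulus, with the second coordinate increasing toward the center. By the same theorem, $s$ and $s'$ are joined on it by a path of immersions $g_t$. Let $\beta\colon[-1,1]\to[0,1]$ be smooth, equal to $0$ near $-1$ and to $1$ near $1$. For a fine subdivision $0=t_0<\dots<t_l=1$, the maps $h_i=(1-\beta)g_{t_{i-1}}+\beta g_{t_i}$ are immersions of $S^{n-1}\times[-1,1]$.

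Replace this closed annulus by $2l-1$ consecutive copies of itself, with alternating directions. This does not change the diffeomorphism type of $(E,D)$. Map the copies to $\RR^n$ by $h_1,g_{t_1},h_2,\dots,g_{t_{l-1}},h_l$, and use $s$ outside them and $s'$ inside. Let $E_-$ be the union of the copies in even position.
\end{proof}

\section{Walls and embeddings}\label{sec:walls}
Fix an even $m$, and write $P=P_m$ and $\cU=\cU_m$. Let $R$ be the ring of integers of the totally real field $k=\QQ(\sqrt5,\cos\frac\pi m)$. As $m$ is even, $\cU\subset k^n$. Choose a positive $a\in R$ that is negative under all other embeddings of $k$, with $a=\omega$ if $m=2$. Put
\[
 q=-ax_0^2+x_1^2+\dots+x_n^2,
\]
and let $\ip\cdot\cdot$ be the associated bilinear form. The conjugates of $q$ are positive definite, so $q$ is anisotropic over $k$. We view $\HH^n$ as the upper sheet of $q=-1$. The group $P$ acts on the last $n$ coordinates, and fixes the point $o\in\HH^n$ on the line $\RR e_0$.

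Let $\cM=Re_0+\sum_{u\in\cU}Ru$. For an integer $j\ge3$, let $\Gamma(j)<\mathrm{SO}_0(q,\RR)$ be the group of elements that preserve $\cM$ and act trivially on $\cM/j\cM$. It is a torsion-free cocompact arithmetic lattice of simplest type, normalized by $P$. We need two known properties of such lattices.

\begin{thm}\label{thm:special}
Let $\Gamma$ be a torsion-free cocompact arithmetic hyperbolic lattice of simplest type.
\begin{enumerate}
\item If $\Lambda<\Gamma$ is convex cocompact, then every compact subset of $\Lambda\backslash\HH^n$ embeds in $\Gamma'\backslash\HH^n$ for some finite-index subgroup $\Gamma'<\Gamma$ containing $\Lambda$.
\item If $A$ is a finite abelian group and $i>0$, then every class in $H^i(\Gamma;A)$ vanishes on a finite-index subgroup.
\end{enumerate}
\end{thm}

Part (1) is the separability theorem of Bergeron, Haglund and Wise~\cite{bhw}, in the topological form due to Scott~\cite{scott}. Part (2) holds because $\Gamma$ is virtually compact special~\cite{bhw,hw}, and such groups are good in the sense of Serre, see~\cite{mz}.

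\subsection{Widely spaced walls}
Let $\cA$ be the finite set of hyperplanes $u^\perp\subset\HH^n$ with $u\in\cU$. They all pass through $o$.

\begin{lemma}\label{lem:wide}
Let $\rho>0$ and $j>2\cosh2\rho+2$. Suppose that the hyperplanes $\gamma_iu_i^\perp$, with $\gamma_i\in\Gamma(j)$ and $u_i\in\cU$, all meet a closed ball of radius $\rho$. Then a single element of $\OO(q,\RR)$ sends each $u_i$ to $\gamma_iu_i$. In particular, $u_1=u_2$ implies $\gamma_1u_1=\gamma_2u_2$.
\end{lemma}
\begin{proof}
Since $\ip\cM\cM\subset\frac12R$, the number $\ip{\gamma_iu_i}{\gamma_lu_l}-\ip{u_i}{u_l}$ lies in $\frac j2R$. Its absolute value is at most $\cosh2\rho+1$, and that of its other conjugates is at most $2$. Taking the norm shows that it is zero. So the two families of vectors have the same Gram matrix. As $q$ is anisotropic over $k$, they also satisfy the same linear relations, and Witt's theorem applies.
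\end{proof}

We now choose $\rho$. Call an intersection of hyperplanes of $\cA$ and of closed half-spaces bounded by them a \emph{cone}. There is $b>0$ such that
\begin{equation}\label{eq:cones}
 d\Big(x,\bigcap_iA_i\Big)\le b+\max_id(x,A_i)
\end{equation}
for all $x\in\HH^n$ and all nonempty families of cones $A_i$. Indeed, $\sinh d(x,A_i)$ is the Euclidean distance from $(x_1,\dots,x_n)$ to the corresponding polyhedral cone of $\RR^n$. There are finitely many cones, and Hoffman's inequality~\cite{hoffman} bounds the Euclidean distance to an intersection by a constant multiple of the largest distance to its terms.

Next we use the local-to-global principle for quasi-geodesics~\cite[Chapter~3]{cdp}. It gives $\ell>0$ with the following property. If a unit speed path $\alpha$ in $\HH^n$ satisfies
\begin{equation}\label{eq:local}
 d(\alpha(s),\alpha(t))\ge|s-t|-2(1+b)\qquad\text{whenever }|s-t|\le\ell,
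\end{equation}
then it is a quasi-geodesic with uniform constants. After increasing $\ell$, we may also assume that such a path has distinct endpoints when its length exceeds $\ell$.

Put $\rho=\ell+1+(|\cA|+1)b$. Choose a multiple $j$ of $5$ as in Lemma~\ref{lem:wide}, and let $\Gamma_0=\Gamma(j)$. The \emph{walls} are the $\Gamma_0$-translates of the hyperplanes of $\cA$. By the lemma, the walls that meet a ball of radius $\rho$ form an isometric copy of a subset of $\cA$.

Partition $\HH^n$ according to the position of a point with respect to each wall (on it, or on either side). The closures of the parts are the \emph{faces}. They are convex, possibly noncompact, and form a locally finite family. A face is an intersection with one term for each wall: the wall itself, or one of its two closed half-spaces.

\subsection{Embedding unions of faces}
Let $\Gamma<\Gamma_0$ have finite index, and let $X=\Gamma\backslash\HH^n$.

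\begin{defin}
Let $K$ be a Hausdorff space and let $g\colon K\to X$ be continuous and locally injective. A \emph{cell} of $K$ is a continuous lift $\sigma\colon F\to K$ of the projection $F\to X$ of a face. We use the same word for its image.
\end{defin}

Two lifts of a connected set that agree at one point agree everywhere. Suppose that $K$ is compact. Then $g$ has finite fibers, so each face $F$ has finitely many lifts. The stabilizer of $F$ in $\Gamma$ is cocompact on $F$, and a finite-index subgroup preserves each lift. Since there are finitely many orbits of faces, the cells of $K$ are finitely many compact sets.

\begin{prop}\label{prop:embed}
Suppose that $K$ is compact, connected, and the union of its cells. Then $\Lambda=g_*\pi_1(K)$ is convex cocompact, and the lift $K\to\Lambda\backslash\HH^n$ is injective. Hence $g$ lifts to an embedding of $K$ in a finite cover of $X$.
\end{prop}
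\begin{proof}
By the discussion above, $g$ identifies a neighborhood of any point of $K$ with the part of a small ball that lies in some of the faces through its center. So $K$ has a universal cover $\widetilde K$, with a lifted map $\tilde g\colon\widetilde K\to\HH^n$. Measuring the lengths of paths in $\HH^n$ makes $\widetilde K$ a proper geodesic space. It is a locally finite union of cells $\sigma\colon F\to\widetilde K$ with $\tilde g\sigma=\mathrm{id}$. If two cells meet, they agree on the whole intersection of their faces, since this is convex.

Let $x,y\in\widetilde K$ satisfy $d(x,y)\le\ell$, and let $\bar x,\bar y$ be their images. We claim that $\bar x=\bar y$ only if $x=y$, and that
\begin{equation}\label{eq:claim}
 d(x,y)\le d(\bar x,\bar y)+2(1+b).
\end{equation}
Consider the closed balls about $\bar x$ of radius $\ell+1+ib$, for $0\le i\le|\cA|+1$. Each meets at most $|\cA|$ walls, so two consecutive ones meet the same walls. Let $B$ be the larger of the two. By~\eqref{eq:cones}, some point $z\in B$ lies on all the walls that meet $B$. Therefore every face that meets $B$ contains $z$.

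A geodesic from $x$ to $y$ has image in $B$. Cover it by finitely many cells that meet it. All their faces contain $z$, and two of them that intersect lift $z$ to the same point. By connectedness, they all do. We thus find cells $\sigma\colon F\to\widetilde K$ through $x$ and $\sigma'\colon F'\to\widetilde K$ through $y$ that agree on $F\cap F'\ni z$. If $\bar x=\bar y$, it follows that $x=y$.

The triangle $\bar xz\bar y$ is $1$-thin, so some $p\in[\bar x,\bar y]$ lies within distance $1$ of both $F$ and $F'$. Let $A\supset F$ and $A'\supset F'$ be obtained by keeping only the conditions imposed by the walls that meet $B$. Then $A\cap B=F\cap B$ and $A'\cap B=F'\cap B$. By~\eqref{eq:cones}, there is $w\in A\cap A'$ with $d(p,w)\le1+b$. The radius of $B$ is at least $\ell+1+b$, so $w\in F\cap F'$. The path $[\bar x,w]\cup[w,\bar y]$ lifts to a path from $x$ to $y$, which proves~\eqref{eq:claim}.

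By the claim, images of geodesics of $\widetilde K$ satisfy~\eqref{eq:local}. So $\tilde g$ is an injective quasi-isometric embedding. This gives the first two assertions, and the last follows from Theorem~\ref{thm:special}(1).
\end{proof}

\section{An equivariant hyperbolization}\label{sec:hyperbolization}
Fix a closed manifold $E$ and a $P$-bundle $V=\widetilde E\times_P\RR^n$. Call a subgroup $\Gamma<\Gamma_0$ \emph{admissible} if it has finite index and is normalized by $P$. Every finite-index subgroup contains an admissible one. For admissible $\Gamma$, the group $P$ acts on $X=\Gamma\backslash\HH^n$ and fixes the image of $o$.

\subsection{Choosing the lattice}
Consider the fiber bundle $X_E=\widetilde E\times_PX\to E$, with vertical tangent bundle $T_v=\widetilde E\times_PTX$. The next lemma is a relative form of the virtual stable parallelizability of hyperbolic manifolds, which goes back to Deligne and Sullivan~\cite{ds}.

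\begin{lemma}\label{lem:vertical}
For some admissible $\Gamma$, and hence for all its admissible subgroups, $T_v$ is stably isomorphic to the pullback of $V$.
\end{lemma}
\begin{proof}
The point $o$ defines a section $E\subset X_E$, along which $T_v=V$. The difference $\xi=T_v-V$ thus lies in the direct summand $KO^0(X_E,E)$ of $KO^0(X_E)$. Both $T_v\oplus\varepsilon$ and $V$ are flat, so they have zero rational Pontryagin classes, and $\xi$ has finite order $l$. Hence $\xi$ is the Bockstein of an element of $KO^{-1}(X_E,E;\ZZ/l)$.

Now take direct limits over admissible subgroups. For finite $A$, the limit of $\widetilde H^*(X;A)$ is zero by Theorem~\ref{thm:special}(2). By the relative Serre spectral sequence over the finite complex $E$, so is the limit of $H^*(X_E,E;A)$. The theory $KO^*(\,\cdot\,;\ZZ/l)$ has finite coefficient groups, and all the spaces have the same dimension. By the Atiyah--Hirzebruch spectral sequence, the limit of $KO^{-1}(X_E,E;\ZZ/l)$ is zero. So $\xi$ vanishes for some admissible subgroup.
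\end{proof}

A \emph{flat} is the intersection of a nonempty subset of $\cA$. If $L$ is a flat, $\gamma\in\Gamma$ and $\gamma L$ meets $L$, then $\gamma L=L$ by Lemma~\ref{lem:wide}. So the image $Y_L$ of $L$ in $X$ is a connected, closed, embedded submanifold.

\begin{lemma}\label{lem:clean}
Every admissible group has an admissible subgroup for which $Y_L\cap Y_{L'}=Y_{L\cap L'}$ for all flats $L,L'$.
\end{lemma}
\begin{proof}
We arrange this for flats of dimension at most $d$, by induction. The case $d=0$ is clear. Suppose that it holds for $d-1$. On the disjoint union of the $Y_L$ with $\dim L\le d$, declare $(x,L)\sim(x,L')$ if $x\in Y_{L\cap L'}$.

This relation is transitive. Indeed, let $x\in Y_{L\cap L'}\cap Y_{L'\cap L''}$. If $L'$ lies in $L$ or in $L''$, then clearly $x\in Y_{L\cap L''}$. Otherwise both intersections have dimension less than $d$, and the induction hypothesis gives the same conclusion. The relation is also closed. So the quotient $K$ is compact and Hausdorff, and it is connected since each $Y_L$ contains the base point.

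The natural map $K\to X$ is locally injective, because $Y_{L\cap L'}$ is open in $Y_L\cap Y_{L'}$. Each flat is a union of faces, so $K$ is the union of its cells. By Proposition~\ref{prop:embed}, $K$ embeds in $\Gamma'\backslash\HH^n$ for a finite-index subgroup $\Gamma'$ that contains the image $\Lambda$ of $\pi_1(K,o)$. As $P$ acts on $(K,o)$, it normalizes $\Lambda$. We may therefore replace $\Gamma'$ by the intersection of its $P$-conjugates. In this cover, the submanifolds associated with the flats of dimension at most $d$ are the images of the $Y_L\subset K$, and they intersect as required.
\end{proof}

From now on, $X=\Gamma\backslash\HH^n$ satisfies the conclusions of both lemmas.

\subsection{The map to Euclidean space}

\begin{prop}\label{prop:psi}
There are a connected infinite cover $\widehat X\to X$, a lift of the action of $P$, and a proper, continuous, $P$-equivariant map $\psi\colon\widehat X\to\RR^n$, such that:
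\begin{enumerate}
\item the image of every cell of $\widehat X$ has diameter at most $1$;
\item every ball of radius $1$ contains a nonempty open set over which $\psi$ is a homeomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Pi\subset\RR^n$ be the Minkowski sum of the segments $[-u,u]$, one for each pair $\pm u\in\cU$. It is the product of a regular $2m$-gon in each plane block and a segment in the line block. Glue the opposite sides of each polygon by translations, and the two ends of the segment. Since $m$ is even, the vertices of each polygon become a single point. We get a closed orientable manifold $Q$, a product of surfaces and at most one circle. It has a $P$-invariant product metric of nonpositive curvature: use flat squares if $m=2$, and regular hyperbolic polygons with angles $\pi/m$ otherwise.

We first construct a map $\phi\colon X\to Q$. Fix a small $\delta\in(0,1)$, put $\kappa(t)=\max(-1,\min(1,t/\delta))$, and define the $P$-equivariant map
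\[
 \Theta\colon\HH^n\to\Pi,\qquad\Theta(x)=\frac12\sum_{u\in\cU}\kappa(\ip xu)\,u.
\]
Call $x\in\HH^n$ \emph{standard} if $|\ip x{\gamma u}|\le\delta$, with $\gamma\in\Gamma$ and $u\in\cU$, implies $\gamma u=u$. The standard points form an open $P$-invariant set, which contains $o$ by Lemma~\ref{lem:wide}.

\emph{Every $\bar x\in X$ has a standard lift.} Let $I$ be the set of $H\in\cA$ with $d(\bar x,Y_H)\le\delta$. If $I$ is empty, any lift is standard. Otherwise let $L=\bigcap I$. Then $\bigcap_{H\in I}Y_H=Y_L$ by Lemma~\ref{lem:clean}. By compactness, if $\delta$ is small enough (independently of $\bar x$), we have $d(\bar x,Y_L)\le1$. Take a lift $x$ with $d(x,L)\le1$. If $|\ip x{\gamma u}|\le\delta$, then $u^\perp\in I$. So $u^\perp$ and $\gamma u^\perp$ both meet the unit ball about $x$, and $\gamma u=u$ by Lemma~\ref{lem:wide}.

\emph{If $x$ and $\gamma x$ are standard, then $\Theta(x)$ and $\Theta(\gamma x)$ agree in $Q$.} The set $J$ of vectors $u\in\cU$ with $|\ip xu|\le\delta$ is the same for the two points, and $\gamma$ fixes its elements. We argue in each block. If the vectors of $J$ in the block span it, the two components of $\Theta$ are equal. If there are none, both components are vertices. In the remaining case the block is a plane and contains one pair $\pm u\in J$. Subtracting $\ip xu u$ from $x$ does not change the sign of $\ip x{u'}$ for the other $u'$ in the block, and likewise for $\gamma x$. So both components lie on sides parallel to $u$, at displacement $\kappa(\ip xu)u$ from the midpoint. Such points are identified in $Q$.

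Thus $\Theta$, restricted to standard points, induces a continuous equivariant map $\phi\colon X\to Q$. Let $x'$ be the reflection of $x$ in $u^\perp$. If $\ip xu\ne0$, the monotonicity of $\kappa$ gives
\begin{equation}\label{eq:sign}
 4\ip{\Theta(x)}u\ip xu=\ip{\Theta(x)-\Theta(x')}{x-x'}>0.
\end{equation}
In particular $\Theta^{-1}(0)=\{o\}$. Near $o$, the map $\Theta$ is an invertible linear function of $(x_1,\dots,x_n)$. So $\phi$ is a homeomorphism over a neighborhood of $0\in Q$. It has degree one, and is therefore surjective on fundamental groups.

Let $Q^\circ$ be the complement in $Q$ of the images of the sets $\Pi\cap u^\perp$. It is a product of open polygons, centered at the vertex of each surface, and at most one open arc. Its lifts to the universal cover $\widetilde Q$ are isometric and bounded. By~\eqref{eq:sign}, points that lie on no wall are sent to $Q^\circ$. Every face lies in the closure of a component of the complement of the walls. Hence the lifts of all the maps $F\to X\to Q$ to $\widetilde Q$ have images of uniformly bounded diameter.

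Let $\widehat X=X\times_Q\widetilde Q$, and let $P$ act on $\widetilde Q$ fixing a lift of $0$. The inverse of the exponential map at this lift is an equivariant $1$-Lipschitz homeomorphism $\widetilde Q\to\RR^n$. Compose it with the proper map $\widehat X\to\widetilde Q$. The lifts of $0$ are coarsely dense in $\widetilde Q$, so a small multiple of this composite satisfies (1) and (2).
\end{proof}

\subsection{Pulling back}
Let $s\colon U\to\RR^n$ be a local diffeomorphism and let $\eta>0$. For $C\subset U$, put
\[
 \cH(C)=\{(e,x)\in C\times\widehat X : s(e)=\eta\psi(x)\}.
\]
The projection $\cH(U)\to\widehat X$ is a local homeomorphism. It makes $\cH(U)$ a hyperbolic manifold, in general incomplete and possibly disconnected. If $C$ is compact, so is $\cH(C)$.

\begin{lemma}\label{lem:pullback}
Let $C\subset U$ be compact. For all small $\eta$, the map $\cH(C)\to X$ lifts to an embedding in a finite cover of $X$, possibly disconnected. On each component of $\cH(C)$, it also lifts to an embedding in $\Lambda\backslash\HH^n$, for some convex cocompact $\Lambda<\Gamma$ of infinite index.
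\end{lemma}
\begin{proof}
Let $C'$ be a compact neighborhood of $C$. For small $\eta$, every $e\in C$ has a neighborhood in $C'$ that $s$ maps diffeomorphically onto the ball of radius $2\eta$ about $s(e)$. Let $(e,x)\in\cH(C)$. By Proposition~\ref{prop:psi}(1), $\eta\psi$ maps any cell of $\widehat X$ through $x$ into this ball. So that cell lifts to a cell of $\cH(C')$ through $(e,x)$.

The union $K$ of the cells of the compact space $\cH(C')$ therefore contains $\cH(C)$. It is compact and has finitely many components, and Proposition~\ref{prop:embed} applies to each of them. The resulting groups have infinite index because $K\to X$ factors through $\widehat X$.
\end{proof}

\section{Hyperbolic manifolds in every cobordism class}\label{sec:main}
We can now carry out the gluing described in the introduction. The second part of the next statement is only needed for classes of odd Euler characteristic.

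\begin{thm}\label{thm:glue}
Let $E$ be a connected closed $n$-manifold whose tangent bundle is a $P$-bundle, with $P=P_m$. There are a connected closed hyperbolic manifold $M$, covering the orbifold $\Gamma_0P\backslash\HH^n$, and a tangential map $f\colon M\to E$ of degree one.

If $E$ contains a non-separating $(n-1)$-sphere, we can also arrange that $M$ contains a connected, closed, two-sided, non-separating smooth hypersurface $\Sigma$ with the following property. A neighborhood of $\Sigma$ embeds in $\Lambda\backslash\HH^n$, compatibly with the maps to the orbifold, for some convex cocompact $\Lambda<\Gamma_0$ of infinite index.
\end{thm}
\begin{proof}
Take $X$ and $\psi$ as in Section~\ref{sec:hyperbolization}, for $V\simeq TE$. Take $D$, $E_\pm$ and $s_\pm$ as in Lemma~\ref{lem:fold}, with $D$ disjoint from the given sphere, if any. Extend $s_-$ to an immersion of a slightly larger open manifold, and let $\eta$ be small. By Lemma~\ref{lem:pullback}, we may regard $\cH(E_-)$ as a subset of a finite cover $X'$ of $X$. The inclusion is an open local isometry on $\cH(\interior E_-)$. Define
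\[
 M_+=\cH(\interior\widetilde E_+)/P,\qquad
 M_-=X'\setminus\cH\big(E_-\setminus(S\times[0,1))\big).
\]
Both are hyperbolic manifolds, since $P$ acts freely on $\widetilde E$. As $s_+$ and $s_-$ agree on the collars, both contain $O=\cH(S\times(0,1))$ as an open subset. Let
\[
 M=M_+\cup_OM_-.
\]
The collar coordinate on $O$ extends to a continuous function $t\colon M\to[0,1]$, equal to $1$ on $M_+\setminus O$ and to $0$ on $M_-\setminus O$. Since $M_+=\{t>0\}$ and $M_-=\{t<1\}$, the space $M$ is Hausdorff. The set $\{t\ge\frac12\}$ is compact because $\psi$ is proper, and $\{t\le\frac12\}$ is closed in $X'$. Thus $M$ is a closed hyperbolic manifold, and it covers $X/P$.

By the Tietze theorem, the projection of $\cH(S\times[0,1])$ to the collar in $E_+$ extends to a map $h\colon X'\to D\subset\widetilde E$. Writing a bar for images in $X$, define $\mu\colon M\to X_E$ by
\[
 \mu[e,x]=[e,\bar x]\ \text{ on }M_+,\qquad \mu(z)=[h(z),\bar z]\ \text{ on }M_-.
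\]
The formulas agree on $O$. Their second coordinates are local isometries, whose differentials give $TM\simeq\mu^*T_v$. By Lemma~\ref{lem:vertical}, the composite $f\colon M\to X_E\to E$ is tangential.

Over $E\setminus D$, the map $f$ is locally the pullback of $\eta\psi$ by $s_+$. For small $\eta$, Proposition~\ref{prop:psi}(2) shows that $f$ is a homeomorphism over some small open ball in $E\setminus D$. Replace $M$ by the component that contains the preimage of this ball. Then $f$ has degree one.

Finally, the given sphere is simply connected, so it has a closed bicollar $C\subset E\setminus D$ that lifts to $\widetilde E$. Then $f^{-1}(C)\subset\cH(C)$. Collapsing the complement of $\interior C$ gives a map $E\to S^1$ that is nonzero on $H^1(\,\cdot\,;\ZZ_2)$. So is its composite with $f$, which has degree one. A smooth approximation of this composite has a regular fiber in $f^{-1}(\interior C)$. The fiber is two-sided and nonzero in mod $2$ homology, so it has a non-separating component $\Sigma$. If $\eta$ was chosen small enough, Lemma~\ref{lem:pullback} for $C$ gives the required embedding.
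\end{proof}

\subsection{Tangential maps and oriented classes}

\begin{proof}[Proof of Theorem~\ref{thm:tangential}]
If $M$ is hyperbolic, then $TM\oplus\varepsilon$ is flat and has zero rational Pontryagin classes. A map of degree one is injective on rational cohomology, so the condition is necessary. For sufficiency when $n\ge3$, compose the maps given by Proposition~\ref{prop:finite}, Lemma~\ref{lem:unstable} and Theorem~\ref{thm:glue}. When $n=2$, take the connected sum of $N$ with a surface of genus two.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:domination}]
By Serre's finiteness theorem, framed bordism agrees rationally with homology. So the given manifold receives a map of nonzero degree from a connected stably parallelizable manifold $N$. As $w_n(N)=0$, its Euler characteristic is even, and Theorem~\ref{thm:tangential} applies to $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oriented}]
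A class has finite order exactly when its Pontryagin numbers vanish~\cite{thom}. This proves necessity. For the converse we use two results of Wall~\cite{wall}: all torsion in $\Omega_n$ has order two, and oriented classes are determined by their Pontryagin and Stiefel--Whitney numbers.

Let $[Y]$ have finite order. Take an oriented manifold with boundary $Y\sqcup Y$, and identify the two copies. In the resulting closed manifold $Z$, the hypersurface $Y$ is dual to $w_1$. By Proposition~\ref{prop:split}, $Z$ is cobordant to a manifold $Z'$ whose tangent bundle is stably a sum of line bundles. Let $Y'\subset Z'$ be a hypersurface dual to $w_1$. It is orientable and has zero rational Pontryagin classes. The Stiefel--Whitney numbers of a hypersurface dual to $w_1$ are determined by those of the ambient manifold, so $[Y']=[Y]$ in $\Omega_n$.

Let $N$ be the oriented connected sum of $S^n$ and the components of $Y'$. It still has zero rational Pontryagin classes. Hence its signature is zero and its Euler characteristic is even. The hyperbolic manifold given by Theorem~\ref{thm:tangential} is orientable and has the same characteristic numbers as $Y$.
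\end{proof}

\subsection{Odd Euler characteristic}
From now on $m=2$, so that $R=\ZZ[\omega]$, $\cM=R^{n+1}$, and $q$ is the unimodular form of Theorem~\ref{thm:unoriented}. The ring $R$ is a principal ideal domain in which $2$ is prime and totally positive units are squares, and $R/(\sqrt5)=\mathbb F_5$. We regard $\HH^n$ as the space of negative lines, so that all of $\OO(q,R)$ acts on it. Let
\[
 \Delta=\{\gamma\in\OO(q,R):\gamma\equiv I\bmod\sqrt5\},\qquad\Xodd=\Delta\backslash\HH^n.
\]
If $\zeta$ is an eigenvalue of a torsion element of $\Delta$, then $(\zeta-1)/\sqrt5$ is an algebraic integer all of whose conjugates have modulus less than $1$. So $\zeta=1$. Hence $\Delta$ is torsion-free, and $\Xodd$ is a closed hyperbolic manifold. Note that $\Gamma_0<\Delta$.

\begin{prop}\label{prop:odd}
For every even $n\ge2$, the Euler characteristic of $\Xodd$ is odd.
\end{prop}
\begin{proof}
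The reflections $\tau_1,\dots,\tau_n$ in $e_1,\dots,e_n$ generate a $2$-group acting on $\Xodd$. It suffices to show that its fixed set is finite, of odd cardinality.

Let the negative line $x$ represent a fixed point. Its stabilizer in $\OO(q,R)$ is finite, so it injects under reduction modulo $\sqrt5$. Hence there is a unique $\sigma_i\in\Delta\tau_i$ preserving $x$, and the $\sigma_i$ are distinct commuting involutions. Since $2$ is invertible in the localization of $R$ at $\sqrt5$, the eigenspaces of $\sigma_i$ have the same dimensions as those of its reduction. So $\sigma_i$ is the reflection in a primitive vector $v_i\in R^{n+1}$, with
\[
 v_i\equiv c_ie_i\pmod{\sqrt5},\qquad c_i\in\mathbb F_5^\times.
\]
The $v_i$ are pairwise orthogonal. Either $x=\RR v_i$ for one index $i$, and we say that the fixed point has \emph{type $i$}, or $x$ is the orthogonal complement of all the $v_i$, and we say that it has \emph{type $0$}. The type does not depend on the representative $x$. The fixed set is a countable closed submanifold, hence finite.

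Permutations of $e_1,\dots,e_n$ normalize $\Delta$, so the types $1,\dots,n$ occur equally often. As $n$ is even, it remains to show that the image of $o$ is the only point of type $0$.

Let $x$ have type $0$. Then $q(v_i)$ is totally positive. There is $w\in R^{n+1}$ with $\ip w{v_i}=1$, and $w-\sigma_iw=2v_i/q(v_i)$ is integral. So $q(v_i)$ divides $2$. After scaling $v_i$ by a unit, $q(v_i)$ is $1$ or $2$. But $q(v_i)\equiv c_i^2$, and $2$ is not a square in $\mathbb F_5$. Thus $q(v_i)=1$ and, after a change of sign, $v_i\equiv e_i$.

The span of $v_1,\dots,v_n$ is then an orthogonal summand of $R^{n+1}$, with complement $Rv_0$. Comparing determinants, we may scale $v_0$ so that $q(v_0)=-\omega$. Then $v_0\equiv\pm e_0$, and we choose the sign so that $v_0\equiv e_0$. The map $e_i\mapsto v_i$, $0\le i\le n$, lies in $\Delta$ and sends $o$ to $x$.
\end{proof}

\subsection{Connected representatives}
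A cover of odd degree has the same Stiefel--Whitney numbers as its base. We will join such a cover of $\Xodd$ to the manifold of Theorem~\ref{thm:glue}.

\begin{lemma}\label{lem:oddcover}
Let $n$ be even, and let $\Lambda<\Delta$ be convex cocompact of infinite index. Every compact set $C\subset\Lambda\backslash\HH^n$ embeds, over $\Xodd$, in a connected cover of $\Xodd$ of odd degree.
\end{lemma}
\begin{proof}
The image $Y$ of $e_1^\perp$ in $\Xodd$ is a component of the fixed set of $\tau_1$, hence an embedded closed hypersurface. It does not separate. Otherwise $\tau_1$ would exchange its two sides, so $\Xodd$ would be a double and have even Euler characteristic. Let $\Lambda_1<\Delta$ be the stabilizer of $e_1^\perp$, so that $Y$ lifts to $\Lambda_1\backslash\HH^n$.

Both $\Lambda$ and $\Lambda_1$ act freely on nonempty domains of discontinuity. Around distinct points of these domains, choose small half-spaces $B$ and $B_1$. If they are small enough, then together with their ideal boundaries they embed in the respective quotients, and they miss $C$ and $Y$ respectively. A high power $\gamma$ of a suitable loxodromic element of $\Delta$ maps the complement of $B_1$ into the interior of $B$. Thus $\gamma B_1$ contains the half-space $B'$ opposite to $B$.

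By Klein's combination theorem~\cite{maskit}, the group generated by $\Lambda$ and $\gamma\Lambda_1\gamma^{-1}$ is convex cocompact. Its quotient is obtained from the two quotients by deleting the interiors of $B$ and $B'$ and gluing. It contains disjoint copies of $C$ and $Y$. By Theorem~\ref{thm:special}(1), so does a connected finite cover $W$ of $\Xodd$.

If $W$ has odd degree, we are done. Otherwise, cut $W$ along its copy of $Y$, and cut $\Xodd$ along $Y$. The boundary of each is the unit normal bundle of $Y$. Glue one to the other by $v\mapsto-v$. The result covers $\Xodd$ with degree $\deg W+1$ and contains $C$. It is connected because $Y$ does not separate $\Xodd$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unoriented}]
For $n=2$, take $\Xodd$ and its orientation cover. Let $n\ge3$ and $\alpha\in\cN_n$. If $\alpha$ has even Euler characteristic, Proposition~\ref{prop:split} and Lemma~\ref{lem:unstable} give a connected representative $E$ that contains a non-separating sphere and whose tangent bundle is a $P_2$-bundle. Theorem~\ref{thm:glue} gives a connected closed hyperbolic manifold in $\alpha$. It covers the stated orbifold, since $\Gamma_0P_2<\OO(q,R)$.

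Suppose that $\alpha$ has odd Euler characteristic, so $n$ is even. By Proposition~\ref{prop:odd}, the first case applies to $\alpha+[\Xodd]$. It gives a manifold $M$ with a hypersurface $\Sigma$ as in Theorem~\ref{thm:glue}. By Lemma~\ref{lem:oddcover}, a neighborhood of $\Sigma$ also embeds isometrically in a connected cover $W$ of $\Xodd$ of odd degree.

Cut $M$ and $W$ along $\Sigma$, and glue each side in $M$ to the opposite side in $W$. The result $M'$ is a closed hyperbolic manifold covering the same orbifold. It is connected because $\Sigma$ does not separate $M$. Attaching $\Sigma\times[-1,1]^2$ to $(M\sqcup W)\times[0,1]$ along the two bicollars of $\Sigma$, with the direction of one of them reversed, gives a cobordism from $M\sqcup W$ to $M'$. Therefore
\[
 [M']=[M]+[W]=\alpha+[\Xodd]+[\Xodd]=\alpha.\qedhere
\]
\end{proof}

\end{document}
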